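# Minimal energy points as inexact needlet cubature: Korevaar's discrepancy conjecture on the sphere

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that minimizers of the Riesz $s$-energy on $\mathbb S^d$ have spherical cap discrepancy $O(N^{-1/d})$ for $-2<s<d-\frac12$. The case $s=d-1$ is Korevaar's conjecture for the sphere. We also prove that minimizers are well separated for all $-2<s<d$, and that they are QMC designs for $H^t$ when $d/2<t<d-s+\frac12$.

## 1. Results

Let $d\ge2$ and $-2<s<d$. A *minimizer* is a configuration $X=\{x_1,\dots,x_N\}\subset\mathbb S^d$ minimizing $\sum_{i\ne j}|x_i-x_j|^{-s}/s$. For $s=0$ the summand is $-\log|x_i-x_j|$. Let $\sigma$ be normalized surface measure, and put
$$\operatorname{disc}(X)=\sup_{\text{caps }B}\Big|\frac{\#(X\cap B)}N-\sigma(B)\Big|.$$

### Previous results

*Discrepancy.* Korevaar [K] conjectured in 1996 that $\operatorname{disc}(X)=O(N^{-1/d})$ for $s=d-1$. Götz [G] proved $O(N^{-1/d}\log N)$. Whether the conjecture extends to other $s$ is listed as open in [BG]. Marzo and Mas [MM] obtained $O(N^{-2/(d(d-s+1))})$ for $0\le s\le d-2$ and $O(N^{-2(d-s)/(d(d-s+4))})$ for $d-2<s<d$. This includes Wolff's $O(N^{-1/3})$ for logarithmic energy on $\mathbb S^2$. Brauchart's bound $O(N^{-(d-s)/(d(d-s+2))})$ is better for large $d-s$; see [MM].

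*Separation.* Separation of order $N^{-1/d}$ is known for $d-2\le s<d$ [D, DS]. For $0\le s<d-2$ the known order is $N^{-1/(s+2)}$; see [DM, MM].

*Cubature.* A sequence of configurations is a *QMC design sequence for $H^t(\mathbb S^d)$* if its equal-weight worst-case error has the optimal order $N^{-t/d}$. The supremum of such $t$ is its *strength*. For $-2<s<0$, minimizers have this property when $d/2<t\le(d-s)/2$ [BSSW]. For larger $t$, and for $s\ge0$, the evidence was numerical [BSSW, TM].

### New results

Throughout, $X$ is any minimizer, and constants are independent of $N$ and $X$.

**Theorem A.** If $-2<s<d-\frac12$, then $\operatorname{disc}(X)\le CN^{-1/d}$. More generally, for every Borel set $B\subset\mathbb S^d$,
$$\Big|\frac{\#(X\cap B)}N-\sigma(B)\Big|\le C\,\sigma\{x:\operatorname{dist}(x,\partial B)\le N^{-1/d}\}.$$
If $d-\frac12\le s<d$, then $\operatorname{disc}(X)\le C_\gamma N^{-\gamma/d}$ for every $\gamma<(d-s)/(1-d+s)$.

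**Theorem B.** For all $-2<s<d$, we have $\min_{i\neq j}|x_i-x_j|\ge cN^{-1/d}$, and every cap of radius $CN^{-1/d}$ meets $X$.

**Theorem C.** If $d/2<t<d-s+\frac12$, then
$$\Big|\frac1N\sum_i f(x_i)-\int f\,d\sigma\Big|\le C_tN^{-t/d}\|f\|_{H^t}.$$

By Stolarsky's identity (see [BSSW]), the case $t=(d+1)/2$ shows that minimizers have $L^2$ cap discrepancy of the optimal order $N^{-1/2-1/(2d)}$ whenever $s<d/2$. This covers logarithmic energy in every dimension.

On $\mathbb S^2$, Theorem C gives the following strengths.

| Energy | Previously proved | Theorem C | Numerical value [BSSW] |
|---|---|---|---|
| Sum of distances, $s=-1$ | $\ge3/2$ | $\ge7/2$ | $4$ |
| Logarithmic, $s=0$ | none | $\ge5/2$ | $3$ |
| Coulomb, $s=1$ | none | $\ge3/2$ | $2$ |

We do not reach the numerical values, and we do not treat surfaces other than spheres.

### Method and credit

Our setup resembles that of Brauchart, Grabner, Sloan and Womersley [BGSW]. They drop exactness from needlet cubature and control the resulting error level by level, as a cubature error on products of localized kernels. We treat $X$ as such an inexact rule. Its energy and the variations of that energy are sums over levels of product-rule errors, and these are quadratic in the errors of $X$. Minimality then makes the error bounds improve themselves.

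We adapt several ideas from Coulomb and Riesz gases in Euclidean space:

- screening and induction on scales [RS, AS, PS], which give surface-order discrepancy bounds there when $s=d-2$;
- the Ward identity, and the control of its anisotropic term by an energy comparison [LS];
- the decomposition of a Riesz kernel into dilates of a positive definite function, used for commutator estimates in [HRS].

No theorem from these five papers is needed.

## 2. Levels

The points of a minimizer are distinct. For $s\ge0$ this is clear. For $s<0$, moving two coincident points by $\pm t$ along a geodesic lowers the energy by at least $ct^{|s|}-O(t^2)$. By compactness, the theorems hold for any bounded range of $N$, so we assume $N$ is large.

Rescale to the sphere $M=L\mathbb S^d$ of volume $N$, with volume element $dx$. Put
$$\beta=d-s\in(0,d+2),\qquad \mu=\sum_i\delta_{x_i},\qquad \nu=\mu-dx.$$
For a signed measure $\lambda$, write
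$$\langle K\rangle_\lambda=\iint K(x,y)\,d\lambda(x)\,d\lambda(y),\qquad \|\lambda\|_{\rm loc}=\sup_p|\lambda|(B(p,1)).$$

A *scale* is an integer power of $2$, and sums over $r$ run over scales. Let $r_*$ be the scale in $[4L,8L)$. A function or tensor field is *$r$-smooth* if its derivatives of each order $k\ge0$ are $O_k(r^{-k})$. It is an *$r$-bump* if its support also has diameter $O(r)$. Every family of bumps below has uniform constants.

Fix $m=4d+6$. For $1\le r\le r_*$ and $q\in M$, define
$$a_\lambda(r,q)=r^{-d}\sup_\varphi\Big|\int\varphi\,d\lambda\Big|,\qquad D_\lambda(r)=\sup_q a_\lambda(r,q).$$
The first supremum is over the *test functions* $\varphi\in C_c^\infty(B(q,10r))$ on $\mathbb R^{d+1}$ whose partial derivatives of order $k\le m$ are bounded by $r^{-k}$. We omit the subscript when $\lambda=\nu$. A partition of unity gives $|\int\varphi\,d\lambda|\lesssim r^dD_\lambda(r)$ for $r$-bumps $\varphi$.

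Let $Q_r$ be a maximal $r$-separated subset of $M$. Let $(\theta_{r,q})_{q\in Q_r}$ be a partition of unity on $M$ by $r$-bumps supported in $B(q,2r)$.

### Needlets

Take a $C^\infty$ needlet filter $h\geq 0$, supported in $[\frac12,2]$, with $\sum_rh(rt)^2=1$ for $t>0$. Let $\Lambda_r$ multiply spherical harmonics of degree $\ell$ by $h(r\ell/L)^2$. Then $\Lambda_r=0$ for $r\ge2L$, and $\lambda=\sum_r\Lambda_r\lambda$ if $\lambda(M)=0$. The level-$r$ cubature error of $X$ is
$$b(r)=\|\Lambda_r\nu\|_\infty .$$

We use the standard localization theorem [NPW; DX, §2.6]. If $H$ is smooth and supported in $[\frac14,4]$, the kernel $k_r$ of the multiplier $H(r\ell/L)$ satisfies
$$|\nabla^jk_r(x,y)|\lesssim_{j,n} r^{-d-j}(1+|x-y|/r)^{-n}.\tag{1}$$
Each constant depends on finitely many derivatives of $H$.

**Lemma 1.** For $1\le R\le r_*$,
$$D(R)\lesssim\sum_r\min(1,(r/R)^m)\,b(r).\tag{2}$$
If $\|\lambda\|_{\rm loc}\lesssim1$ and $D_\lambda(r)\lesssim r^{-\gamma}$ with $\gamma>0$, then
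$$\|\nabla^j\Delta^{-n}\Lambda_r\lambda\|_{\rm loc}\lesssim r^{2n-j}\min(1,r^{-\gamma}).\tag{3}$$

*Proof.* By (1), $\|\Delta^{-m/2}\Lambda_r\nu\|_\infty\lesssim r^mb(r)$. Expand $\nu=\sum\Lambda_r\nu$ and, for $r<R$, move $\Delta^{m/2}$ onto the test function. This gives (2). For (3) with $r\ge1$, use (1) to split the kernel into $r$-bumps with summable coefficients. For $r<1$, integrate (1) against $|\lambda|$. ∎

### The energy kernel

Choose a nonzero, radially nonincreasing $\zeta\in C_c^\infty(B(0,1))$ on $\mathbb R^{d+1}$ with $\widehat\zeta\ge0$. A convolution square will do. Normalize it by $\int_0^\infty u^s\zeta'(u)\,du=-1$; the integral converges because $s>-2$. Define
$$g_1(z)=\int_0^1t^{-s}\zeta(z/t)\frac{dt}t,\qquad g_r(z)=\int_{r/2}^rt^{-s}\zeta(z/t)\frac{dt}t\quad(2\le r<r_*),$$
$$g_{r_*}(z)=\int_{r_*/2}^\infty t^{-s}\big(\zeta(z/t)-\zeta(0)\big)\frac{dt}t .$$
**By convention, $g_1$ and its derivatives are $0$ at $z=0$.** Put
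$$g=g_1+\sum_{2\le r\le r_*}(g_r-g_r(0)),\qquad g^R=\sum_{1\le r\le R}g_r.$$
The radial derivative of $g$ is $-|z|^{-s-1}$. So for $z\ne0$, $g$ is our energy kernel plus a constant independent of $N$. The function $g-g_1$ is smooth. The function $g_1$ is nonnegative, $g_1(x-\cdot)$ is integrable on $M$, and $|z|^k|\nabla^kg_1|\lesssim1+g_1$.

Since $\nu(M)=0$, its potential is
$$U=g*\nu=\sum_ru_r,\qquad u_r=g_r*\nu,\qquad |\nabla^ku_r|\lesssim r^{\beta-k}D(r)\quad(r\ge2).\tag{4}$$

A kernel $K$ on $M\times M$ has *level $r$* if it vanishes unless $|x-y|\lesssim r$ and

- for $r\ge2$, $r^sK$ is $r$-smooth;
- for $r=1$, $|K|\lesssim1+g_1(x-y)$.

**Lemma 2 (product errors).** Let $K$ have level $r$ and vanish for $x$ outside a ball of radius $O(t)$, where $t\ge r$.

1. If $r\ge2$, then $|\langle K\rangle_\lambda|\lesssim t^dr^\beta D_\lambda(r)^2$.
2. If $r\ge2$ and $K=0$ for $|x-y|>r$, then $|\langle\theta_{r,q}(x)K\rangle_\lambda|\lesssim r^{d+\beta}a_\lambda(r,q)^2$.
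3. If $r=1$ and $\lambda$ consists of uniformly separated unit atoms and a bounded density, then $|\langle K\rangle_\lambda|\lesssim t^d$.

*Proof.* For part 2, apply the definition of $a_\lambda$ in $y$ to the kernel and its $x$-derivatives of order at most $m$. Then apply it in $x$. This gives $r^{-s}(r^da_\lambda(r,q))^2$. The same argument with $D_\lambda$, summed over $O((t/r)^d)$ points $q$, gives part 1. Part 3 follows by integrating $|K|$. ∎

## 3. Stationarity

For a tangent field $\psi$, put $K_\psi=(\psi(x)-\psi(y))\cdot\nabla g(x-y)$. Define $K_{\psi,r}$ in the same way with $g_r$.

**Lemma 3.** For scales $1\le t<2L$,
$$b(t)\lesssim t^{1-\beta-d}\sup_\psi|\langle K_\psi\rangle_\nu|,\tag{5}$$
where $\psi$ ranges over a uniform family of tangent $t$-bumps. For such $\psi$ and $r\le t$, the kernel $tK_{\psi,r}$ has level $r$. For $r>t$,
$$|\langle K_{\psi,r}\rangle_\nu|\lesssim t^dD(t)\,r^{\beta-1}D(r).\tag{6}$$

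*Proof.* Stationarity of $X$ gives $\langle K_\psi\rangle_\mu=0$. Let $\Phi_\tau$ be the flow of $\psi$. The integral $\int g(\Phi_\tau x-\Phi_\tau y)\operatorname{Jac}\Phi_\tau(y)\,dy$ is constant, by rotation invariance. Differentiating it, with integrable majorant $C_{N,\psi}(1+g_1)$, gives
$$\int K_\psi(x,y)\,dy=-(G\operatorname{div}\psi)(x),\qquad Gf:=g*(f\,dx).$$
This function has integral zero. Expanding $\nu=\mu-dx$ gives the Ward identity
$$\langle K_\psi\rangle_\nu=2\int G\operatorname{div}\psi\,d\nu.$$

By the Funk–Hecke formula, the eigenvalue of $G$ in degree $\ell\ge1$ is
$$c_{d,s}L^\beta\,\frac{\Gamma(\ell+s/2)}{\Gamma(\ell+d-s/2)},\qquad c_{d,s}>0$$
(see [MM, §2; BSSW, §5]). The gamma quotient is comparable to $\ell^{-\beta}$, and its $k$th derivative is $O(\ell^{-\beta-k})$.

Take $\psi=\nabla\Delta^{-1}G^{-1}\Lambda_t(p,\cdot)$. Then $\langle K_\psi\rangle_\nu=2\Lambda_t\nu(p)$. By (1), this field is $t^{1-\beta-d}$ times a sum of $t$-bumps with summable coefficients. This proves (5).

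The assertion for $r\le t$ follows from the mean value theorem. For $r>t$, symmetry gives $\langle K_{\psi,r}\rangle_\nu=2\int\psi\cdot\nabla u_r\,d\nu$, and (4) gives (6). ∎

## 4. Descent to the microscopic scale

**Proposition 4.** We have $\|\nu\|_{\rm loc}\lesssim1$ and $D(r)\lesssim r^{-\beta}$ for $1\le r\le r_*$.

*Proof.* Fix $\kappa$ with $\max(\beta/2,\beta-1)<\kappa<\beta$. We will choose large dyadic constants $A$, $J$ and $\rho_0$, in that order. Put $\varepsilon=J^{-m}$ and consider the statement
$$\mathrm H(\rho):\qquad b(r)\le\varepsilon(\rho/r)^\kappa\quad\text{for all }r\ge\rho.$$

Minimizers are asymptotically uniformly distributed for $-2<s<d$ [BHS, Ch. 6]. Hence, for large $N$, $\mathrm H(\rho)$ holds at the largest scale $\rho\le L/(100AJ)$, since it then involves only boundedly many harmonics.

We show that, from this scale downward, $\mathrm H(\rho)$ implies $\mathrm H(\rho/2)$ as long as $\rho\ge\rho_0$. Put $R=J\rho$. Implied constants are independent of $J$ and $\rho$. Dependence on $A$ is displayed until $A$ is fixed.

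**Step 1: large scales.** The function $\varphi=(\rho^d\Lambda_{4\rho}(p,\cdot))^2$ is a nonnegative polynomial of degree less than $L/\rho$. The addition theorem and (1) give $\varphi\gtrsim1$ on $B(p,c\rho)$ and $\int\varphi\,dx\lesssim\rho^d$. Only the levels $r\ge\rho$ contribute to $\int\varphi\,d\nu$. Thus
$$\mu(B(p,\rho))\lesssim\rho^d\quad\text{for all }p.\tag{7}$$
By (1), $b(r)\lesssim(\rho/r)^d$ for $r<\rho$. So (2) gives
$$D(r)\lesssim\varepsilon(\rho/r)^\kappa+(\rho/r)^m\lesssim\varepsilon(R/r)^\kappa\qquad(r\ge R).\tag{8}$$

**Step 2: a local energy.** Define the finite quantity
$$W=(AR)^{-d}\sup_p\Big[\sum_{x_i\in B(p,AR)}\sum_jg_1(x_i-x_j)+\sum_{1\le r\le R}r^{d+\beta}\sum_{q\in Q_r\cap B(p,AR)}a(r,q)^2\Big].$$
Suppose that kernels $K_r$ have level $r$, vanish for $|x-y|>r$, and vanish for $x$ outside a ball of radius $O(t)$. Then
$$\sum_{1\le r\le R}|\langle K_r\rangle_\nu|\lesssim\max(t,AR)^d(1+W).\tag{9}$$
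For $r\ge2$ this follows from Lemma 2(2). For $r=1$, integrate $|K_1|$ and use $\mu(B(q,3))\lesssim1+a(1,q)$.

**Step 3: an upper bound from minimality.** Let $0\le\chi\le1$ be an $AR$-bump equal to $1$ on $B(p,2AR)$ and supported in $B(p,3AR)$. Moving one point shows that
$$U(x_i)\le U(y)-g(y-x_i)\qquad(y\notin X).\tag{10}$$
For $|z|\le6AR$ we have $-g(z)\le C_A(1+R^{\beta-1})$.

Put $c_\chi=\int\chi^2d\mu\big/\int\chi^2dx$. By (8), $c_\chi=1+O(\varepsilon)$. The measure $\eta=\chi^2(\mu-c_\chi dx)$ has mass zero. Average (10) in $y$ with weight $\chi^2(y)$, and sum over $i$ with weights $\chi^2(x_i)$. We obtain
$$\int U\,d\eta\le C_AR^d(1+R^{\beta-1}).$$

For $r>R$, subtract the constant $u_r(p)$ from $u_r$ and use (4) and (8):
$$\Big|\int u_r\,d\eta\Big|\le C_A\,\varepsilon R^d\cdot\frac Rr\,\varepsilon r^\beta(R/r)^\kappa .$$
Since $\kappa>\beta-1$, these terms sum to at most $C_A\varepsilon^2R^{d+\beta}$.

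Convolution commutes with rotations, and $\int g^R(x-y)\,dy\lesssim R^\beta$. Hence $R^{-\beta}g^R*(\chi^2dx)$ is an $AR$-bump. The part $(1-c_\chi)\chi^2dx$ of $\eta$ therefore contributes $O_A(\varepsilon^2R^{d+\beta})$ to the levels $r\le R$. It follows that
$$\langle\chi^2(x)g^R(x-y)\rangle_\nu\le C_AR^d(1+R^{\beta-1}+\varepsilon^2R^\beta).\tag{11}$$

**Step 4: a lower bound.** Put
$$I(t)=\langle\zeta((x-y)/t)\rangle_{\chi\nu}\ge0,\qquad P=\sum_{i,j}\chi(x_i)\chi(x_j)g_1(x_i-x_j).$$
By (7),
$$P+\int_1^Rt^{-s}I(t)\frac{dt}t\le\langle\chi(x)\chi(y)g^R(x-y)\rangle_\nu+C(AR)^d.\tag{12}$$

Let $k=2m-d-1>|s|$. The Fourier transform on $\mathbb R^{d+1}$ of $\int_0^1t^k\zeta(z/t)\,dt/t$ is
$$\int_0^1t^{2m}\widehat\zeta(t\xi)\frac{dt}t\gtrsim(1+|\xi|)^{-2m}.$$
So this kernel controls the squared $H^{-m}(\mathbb R^{d+1})$ norm. Test functions $\varphi_q$ at scale $1$ with $1$-separated centres satisfy $\|\sum c_q\varphi_q\|_{H^m}^2\lesssim\sum c_q^2$. Duality and rescaling give, for $1\le r\le R$,
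$$\sum_{q\in Q_r\cap B(p,AR)}r^{2d}a(r,q)^2\lesssim\int_0^r(t/r)^kI(t)\frac{dt}t.$$

Multiply by $r^{-s}$ and sum over $r$. The range $t\ge1$ contributes at most a constant times the integral in (12). The range $t<1$ contributes at most $C\int_0^1t^kI(t)\,dt/t\lesssim P+(AR)^d$. To see the last bound, expand $I(t)$, discard the negative cross terms, and use $t^k\le t^{-s}$ for pairs of distinct points. Thus the bracket defining $W$ is at most a constant times the right side of (12), after enlarging $C$.

The kernels $A\chi(x)(\chi(x)-\chi(y))g_r(x-y)$ have level $r$, uniformly in $A$. Combining (9), (11) and (12) gives
$$W\le CA^{-1}(1+W)+C_A(1+R^{\beta-1}+\varepsilon^2R^\beta).$$
Fix $A$ large enough to absorb the first term. If $\rho_0$ is large in terms of $J$, then
$$1+W\lesssim\varepsilon^2R^\beta.\tag{13}$$

**Step 5: closing the induction.** For $r\le R$, the definition of $W$ gives $r^{d+\beta}D(r)^2\lesssim R^dW$. Together with (8) and (13), this yields
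$$D(r)\lesssim\varepsilon J^{d+\beta}(\rho/r)^\kappa\qquad(r\ge\rho/2).$$
For $t\ge\rho/2$, Lemmas 2 and 3 and (9) now give
$$t^\beta b(t)\lesssim J^d(1+W)+\sum_{R<r\le t}r^\beta D(r)^2+tD(t)\sum_{r>t}r^{\beta-1}D(r)\lesssim\varepsilon^2J^{2(d+\beta)}\rho^\beta .$$
Here we used $2\kappa>\beta$ and $\kappa>\beta-1$. Since $m>2(d+\beta)+2$,
$$b(t)\le CJ^{-2}\varepsilon(\rho/t)^\beta\qquad(t\ge\rho/2).\tag{14}$$
For large $J$, this implies $\mathrm H(\rho/2)$.

The induction therefore reaches $\rho=\rho_0$. There (7) and (14) give $\|\nu\|_{\rm loc}\lesssim1$ and $b(r)\lesssim r^{-\beta}$ for $r\ge1$. Also $b(r)\lesssim r^{-d}$ for $r<1$. Apply (2). ∎

**Proof of Theorem B.** Since $D(r)\lesssim r^{-\beta}$, every ball of sufficiently large fixed radius meets $X$. By (4), $\sum_{r\ge2}u_r$ has bounded first and second derivatives.

If $s\ge0$, average (10) over $y\in B(x_i,1)$. This gives $\sum_jg_1(x_i-x_j)\lesssim1$. Separation follows because $g_1(z)\to\infty$ as $z\to0$.

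Let $s<0$. Near $x_i$, the function $U(y)-g(y-x_i)$ equals $\sum_{0<|x_j-x_i|\le2}g(y-x_j)$ plus a function with bounded second derivatives. It is minimal at $x_i$, so its Laplacian there is nonnegative. For $0<|x-y|\le2$,
$$\Delta_yg(y-x)=-(d-2-s)|x-y|^{-s-2}+O(1).$$
The sum has boundedly many terms, and $d-2-s>0$. Hence $|x_i-x_j|^{-s-2}\lesssim1$ for all $j\ne i$. ∎

## 5. Gluing two rules

Call $\lambda$ *$\gamma$-balanced* if $\lambda+dx$ consists of $N$ uniformly separated unit atoms and $D_\lambda(r)\lesssim r^{-\gamma}$. We have shown that $\nu$ is $\beta$-balanced. Korevaar's case is $\beta=1$, and removing the logarithm will require an exponent greater than $1$.

From here through Proposition 8, assume that $\nu$ is $\gamma$-balanced and that one of the following holds:

- **(a)** $\max(1,\frac{1+\beta}2,\beta-1)<\gamma<d+1$ and $\gamma\notin\mathbb Z$;
- **(b)** $\beta\le1$ and $\frac\beta{1+\beta}<\gamma<1$.

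In both cases $\gamma>\max(\beta/2,\beta-1)$. Let $R$ be a sufficiently large scale with $R\le cL$, where $c$ is small. With a large constant $w_0$, define:

| Case | Seam width $w$ | $\delta(r)$ | $\omega$ |
|---|---|---|---|
| (a) | $w_0$ | $r^{-\gamma}$ | $R^{-1}$ |
| (b) | $w_0R^{1-\gamma}$ | $\min(1,w/r)$ | $R^{\beta-\gamma(1+\beta)}\log R$ |

Then $w\le R$, $\omega\le1$, and $r^{-\gamma}\le\delta(r)$ for $1\le r\le R$. Direct summation gives
$$\sum_{1\le r\le R}\frac{\max(r,w)}R\,r^\beta\delta(r)^2\lesssim\omega.\tag{15}$$
In particular,
$$R^{-\gamma}+\frac wR+R^{\beta-2\gamma}+\sum_{1\le r\le R}\frac rR\,r^{\beta-2\gamma}\lesssim\omega.\tag{16}$$

A set $B$ has *thin boundary* if the $1$-neighbourhood of $\partial B$ has volume $O(t^{d-1})$ in each ball of radius $t\ge1$. A *regular set* has the form $\Omega=\{u<\alpha(\xi)\}$ in geodesic polar coordinates $(u,\xi)$, where $\alpha\asymp R$ has Lipschitz constant $O(R)$ on $\mathbb S^{d-1}$. Caps, regular sets and their complements have thin boundary.

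**Lemma 5 (cutting).** Let $\lambda$ be $\gamma$-balanced and let $B$ have thin boundary. In case (b), $D_{1_B\lambda}(t)\lesssim t^{-\gamma}$. In case (a), there is a measure $\tau$, supported within distance $1$ of $\partial B$ and with $\|\tau\|_{\rm loc}\lesssim1$, such that $\lambda^B=1_B\lambda+\tau$ has mass zero and $D_{\lambda^B}(t)\lesssim t^{-\gamma}$.

*Proof.* Mollify $1_B$ to a $1$-smooth function $\chi$ that equals $1_B$ outside the $1$-neighbourhood of $\partial B$. Let $n=\lfloor\gamma\rfloor$.

The rotation fields $L^{-1}(x_j\partial_k-x_k\partial_j)$, $j<k$, are skew-adjoint and commute with $\Delta$. Their squares sum to $\Delta$. So, if $Y_I$ runs over their ordered products of length $n$, then $(-\Delta)^n=\sum_IY_I^*Y_I$. Put
$$E_{I,r}=Y_I(-\Delta)^{-n}\Lambda_r\lambda,\qquad E_I=\sum_rE_{I,r},\qquad \lambda^B=\sum_IY_I^*(\chi E_I).$$
Note that $\lambda=\sum_IY_I^*E_I$.

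Let $\varphi$ be a test function at scale $t$, and put $f=\chi Y_I\varphi$. Since the boundary is thin,
$$\int\sup_{B(x,1)}|f|\,dx\lesssim t^{d-n},\qquad \int\sup_{B(x,1)}|\nabla f|\,dx\lesssim t^{d-n-1}.$$
Apply (3) directly, and also after writing $E_{I,r}=\operatorname{div}\nabla\Delta^{-1}E_{I,r}$ and integrating by parts. This gives
$$\Big|\int E_{I,r}f\,dx\Big|\lesssim\min\big(r^{n-\gamma}t^{d-n},\ r^{n+1-\gamma}t^{d-n-1}\big).$$
As $n<\gamma<n+1$, the sum over $r$ is $O(t^{d-\gamma})$. Hence $D_{\lambda^B}(t)\lesssim t^{-\gamma}$.

If $n=0$, then $\lambda^B=\chi\lambda$. Replacing $\chi$ by $1_B$ changes $D_{\lambda^B}(t)$ by $O(1/t)$.

If $n\ge1$, then $\lambda^B$ has mass zero. By (3), $\|\nabla^jE_I\|_{\rm loc}\lesssim1$ for $j<n$. The Leibniz rule shows that $\tau=\lambda^B-1_B\lambda$ has the required support and size. ∎

**Lemma 6 (hybrid measure).** Let $\lambda$ be $\gamma$-balanced and $\Omega$ regular. Define the seam $Z=\{\alpha(\xi)\le u<\alpha(\xi)+w\}$ and the exterior $\Omega'=M\setminus(\Omega\cup Z)$. There is a measure
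$$\nu'=1_\Omega\lambda+1_{\Omega'}\nu+v1_Z\,dx,\qquad |v|\le\tfrac12,$$
of mass zero, with $D_{\nu'}(r)\lesssim\delta(r)$ for $r\le R$ and $D_{\nu'}(r)\lesssim r^{-\gamma}$ for $r\ge R$.

*Proof.* In case (b), Lemma 5 gives $|\lambda(\Omega)-\nu(\Omega\cup Z)|\lesssim R^{d-\gamma}$, while $|Z|\gtrsim w_0R^{d-\gamma}$. These constants are independent of $w_0$. For large $w_0$, a constant $v$ with $|v|\le\frac12$ restores mass zero. Its contribution to $D_{\nu'}(r)$ is $O(\min(1,w/r))$ for $r\le R$ and $O(R^{d-\gamma}r^{-d})$ for $r\ge R$.

In case (a), write $\lambda^\Omega+\nu^{\Omega'}=1_\Omega\lambda+1_{\Omega'}\nu+\tau$. Using a $w$-net, split $\tau$ into pieces $\tau_k$ of diameter $O(w)$ and total variation $O(w^{d-1})$. Within distance $O(w)$ of each piece, $Z$ contains a ball of radius comparable to $w$. These balls have bounded overlap.

On the $k$th ball, choose a density $v_k$ with the same moments as $\tau_k$ through degree $n=\lfloor\gamma\rfloor$, in normal coordinates. Rescaling a fixed dual basis of the polynomials gives $|v_k|\lesssim w^{-1}$. All these constants are independent of $w$. So $v=\sum v_k$ satisfies $|v|\le\frac12$ once $w_0$ is fixed large enough.

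By Taylor's theorem, $\sum_k(\tau_k-v_kdx)$ pairs with a test function at scale $t$ to give $O(t^{d-1}t^{-n-1})$. This is $O(t^{d-\gamma})$, and Lemma 5 completes the proof. ∎

Define the localized energy
$$\mathcal E_\lambda(f)=\langle f(x)g^R(x-y)\rangle_\lambda.$$
Call an $R$-bump $0\le F\le1$ *admissible* if the sets $\{F>t\}$, $0<t<1$, are regular with uniform constants.

Every $R$-bump $f$ equals $C(F_1-F_0)$ for admissible $F_0,F_1$. Indeed, take $F_0$ radial, equal to $1$ for $u\le C_1R$ and strictly decreasing to $0$ on $[C_1R,4C_1R]$. Arrange that $\operatorname{supp}f$ lies in the annulus $2C_1R\le u\le3C_1R$ and that $-\partial_uF_0\gtrsim1/R$ there. For large $C$, the implicit function theorem shows that $F_1=F_0+f/C$ is admissible.

**Lemma 7 (comparison).** If $\lambda$ is $\gamma$-balanced and $F$ is admissible, then
$$\mathcal E_\nu(F)\le\mathcal E_\lambda(F)+CR^d\omega.$$

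*Proof.* Fix a regular set $\Omega$ and take $\nu'$ from Lemma 6. The positive measure $\mu'=\nu'+dx$ has mass $N$. It consists of uniformly separated unit atoms and the diffuse part $(1+v)1_Zdx$, which therefore has integer mass.

We split the diffuse part into probability measures $\pi_k$ with supports of bounded diameter. Partition the connected set $Z$ into cells of bounded diameter and volume at least $2$, and root a spanning tree of their adjacency graph. Work from the leaves. Each nonroot cell keeps what its children pass to it, and passes less than one unit of its own mass to its parent, so that it retains integer mass. The root then also has integer mass. Divide each retained measure into equal unit masses.

Sample one point independently from each $\pi_k$, and keep the atoms of $\mu'$. The expected energy of these $N$ points is $\langle g\rangle_{\mu'}-\sum_k\langle g\rangle_{\pi_k}$. Since $g$ is bounded below on bounded sets, this is at most $\langle g\rangle_{\mu'}+C|Z|$. The potential of $dx$ is constant, so minimality of $X$ gives
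$$\sum_r\langle g_r\rangle_\nu\le\sum_r\langle g_r\rangle_{\nu'}+CR^{d-1}w.\tag{17}$$

For $r>R$, the difference between corresponding terms is $\int g_r*(\nu'+\nu)\,d(\nu'-\nu)$. The measure $\nu'-\nu$ has mass zero and is supported in a ball of radius $O(R)$. Subtracting a constant from the integrand bounds the difference by $CR^{d-\gamma}(R/r)r^{\beta-\gamma}$. The sum over $r>R$ is $O(R^{d+\beta-2\gamma})=O(R^d\omega)$.

For $r\le R$, put $e_{r,q}(\lambda)=\langle\theta_{r,q}(x)g_r(x-y)\rangle_\lambda$. If $\operatorname{dist}(q,Z)>3r$, then $e_{r,q}(\nu')$ equals $e_{r,q}(\lambda)$ for $q\in\Omega$ and $e_{r,q}(\nu)$ otherwise. There are $O(R^{d-1}\max(r,w)r^{-d})$ remaining points $q$. At each of them, Lemma 2 bounds all three energies by $Cr^{d+\beta}\delta(r)^2$. Thus (15) and (17) give
$$\sum_{1\le r\le R}\ \sum_{q\in Q_r\cap\Omega}\big(e_{r,q}(\nu)-e_{r,q}(\lambda)\big)\le CR^d\omega.$$

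Take $\Omega=\{F>t\}$ and integrate over $0<t<1$. This replaces $1_\Omega(q)$ by $F(q)$. Finally, $(R/r)(F(x)-F(q))\theta_{r,q}(x)g_r(x-y)$ has level $r$. By Lemma 2 and (16), replacing $F(q)$ by $F(x)$ costs $O(R^d\omega)$. ∎

## 6. Improving the exponent

**Proposition 8.** Under the assumptions of Section 5, $b(R)\lesssim R^{-\beta}\sqrt\omega$ for all scales $R\ge2$.

*Proof.* Bounded $R$ is covered by Proposition 4. By (5), it suffices to prove
$$R\,|\langle K_\psi\rangle_\nu|\lesssim R^d\sqrt\omega\tag{18}$$
for tangent $R$-bumps $\psi$. If $R>cL$, we split $\psi$ into boundedly many bumps at a smaller, comparable scale. So we may assume $R\le cL$.

Write $z=x-y$. For a matrix field $S$, define the stress
$$\mathcal T(S)=\langle(S(x)z)\cdot\nabla g^R(z)\rangle_\nu.$$
Since $g^R$ is radial, $\mathcal T(S)$ depends only on the symmetric part of $S$. Let $\Pi(x)$ be the projection onto $T_xM$. We regard the covariant derivative of a tangent field as the matrix $\nabla V=\Pi\,DV\,\Pi$.

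If $V/R$ is a tangent $R$-bump and $f$ is $R$-smooth, then
$$\langle f(x)(V(x)-V(y))\cdot\nabla g^R(z)\rangle_\nu=\mathcal T(f\nabla V)+O(R^d\omega).\tag{19}$$
Indeed, the normal component of $z$ at $x$ is $|z|^2/(2L)$. By Taylor's theorem, the level-$r$ parts of the two kernels differ by $r/R$ times a kernel of level $r$. Lemma 2 and (16) give (19). For the same reason, $\mathcal T(f\Pi)=\mathcal T(f\,\mathrm{Id})+O(R^d\omega)$ for $R$-bumps $f$.

**Step 1: rotations.** Let $F$ be admissible and let $\mathcal O$ be a rotation. Apply Lemma 7 to $(\mathcal O_*\nu,F)$ and to $(\mathcal O^{-1}_*\nu,F\circ\mathcal O)$. We obtain
$$|\mathcal E_\nu(F)-\mathcal E_\nu(F\circ\mathcal O)|\lesssim R^d\omega.$$
By linearity, this holds for every $R$-bump $f$. Averaging over rotations gives
$$|\mathcal E_\nu(f)|\lesssim R^d\omega\qquad\text{if }\int f\,dx=0.\tag{20}$$

**Step 2: the trace.** Integration by parts in the definition of $g^R$ gives
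$$z\cdot\nabla g^R(z)=-s\,g^R(z)-R^{-s}\zeta(z/R)+\zeta(0)1_{\{z=0\}}.$$
The last term accounts for our convention at $z=0$. For an $R$-bump $f$ of integral zero, it follows that
$$\mathcal T(f\,\mathrm{Id})=-s\,\mathcal E_\nu(f)+O(R^{d+\beta-2\gamma})+\zeta(0)\int f\,d\mu.$$
Here $\int f\,d\mu=\int f\,d\nu=O(R^{d-\gamma})$. By (16) and (20),
$$|\mathcal T(f\Pi)|\lesssim R^d\omega\qquad\text{if }\int f\,dx=0.\tag{21}$$

**Step 3: shears.** Let $V$ be divergence free, with $V/R$ a tangent $R$-bump. Its flow $\Phi_t$, $|t|\le1$, preserves volume and is uniformly bi-Lipschitz. Its derivatives of order $k\ge1$ are $O(R^{1-k})$, and it is the identity outside a ball of radius $O(R)$.

The measure $\lambda_t=(\Phi_t)_*\nu$ is $\gamma$-balanced. For $r\le R$, this follows by composing test functions with $\Phi_t$. For a test function $\varphi$ at scale $r>R$, the function $(r/R)(\varphi\circ\Phi_t-\varphi)$ satisfies the bounds of an $R$-bump through order $m$. Since $\gamma<d+1$,
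$$D_{\lambda_t}(r)\lesssim r^{-\gamma}+(R/r)^{d+1}R^{-\gamma}\lesssim r^{-\gamma}.$$

For admissible $F$, put
$$e(t)=\mathcal E_{\lambda_t}(F)=\langle F(\Phi_tx)\,g^R(\Phi_tx-\Phi_ty)\rangle_\nu.$$
Where $|x-y|\lesssim r\le R$, the first two time derivatives of $\Phi_tx-\Phi_ty$ are $O(|x-y|)$ and equal $r$ times $r$-smooth functions. So the second time derivative of $F(\Phi_tx)g_r(\Phi_tx-\Phi_ty)$ has level $r$. Lemma 2 gives
$$|e''(t)|\lesssim R^d\sum_{r\ge1}r^{\beta-2\gamma}\lesssim R^d.$$
By Lemma 7, $e(t)\ge e(0)-CR^d\omega$. Taking $t=\pm\sqrt\omega$ shows that $|e'(0)|\lesssim R^d\sqrt\omega$.

By (19),
$$e'(0)=\mathcal E_\nu(V\cdot\nabla F)+\mathcal T(F\nabla V)+O(R^d\omega).$$
The $R$-bump $V\cdot\nabla F$ has integral zero, so (20) applies to it. By linearity in $F$,
$$|\mathcal T(f\nabla V)|\lesssim R^d\sqrt\omega\qquad\text{for every $R$-bump }f.\tag{22}$$

**Step 4: decomposing $\nabla\psi$.** Use normal coordinates $u\in\mathbb R^d$ centred in $\operatorname{supp}\psi$, with volume density $\mathcal J$. Let $\chi$ be an $R$-bump equal to $1$ on the $R$-neighbourhood of $\operatorname{supp}\psi$. For a constant traceless symmetric matrix $S$, define
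$$V^j=\frac1{d\,\mathcal J}\sum_k\partial_k\Big(\chi\,\big((Su)_ju_k-(Su)_ku_j\big)\Big).$$
Antisymmetry in $j,k$ shows that $V$ is divergence free. Where $\chi=1$, we have $V=\mathcal J^{-1}Su$, and so $\nabla V=S+O(R/L)$.

Let $S$ run through a basis. For small $c$, the symmetric gradients of the resulting fields $V_k$ form a uniformly conditioned basis of the traceless symmetric tangent tensors near $\operatorname{supp}\psi$. Therefore
$$R\operatorname{sym}\nabla\psi=f_0\Pi+\sum_kf_k\operatorname{sym}\nabla V_k$$
with $R$-bumps $f_k$. The coefficient $f_0=R\operatorname{div}\psi/d$ has integral zero. By (21) and (22), $|\mathcal T(R\nabla\psi)|\lesssim R^d\sqrt\omega$.

Apply (19) with $f=1$ and $V=R\psi$. This bounds the contribution of the levels $r\le R$ to (18). By (6), the levels $r>R$ contribute $O(R^{d+\beta-2\gamma})=O(R^d\omega)$. ∎

**Corollary 9.** If $\beta>\frac12$, then
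$$b(r)+D(r)\lesssim r^{-\beta-1/2}\qquad(1\le r\le r_*).$$
If $\beta\le\frac12$, then $D(r)\lesssim_\gamma r^{-\gamma}$ for every $\gamma<\beta/(1-\beta)$.

*Proof.* By (2), power bounds for $b$ with exponent less than $m$ pass to $D$.

If $\beta>1$, choose a noninteger $\gamma$ with
$$\max\big(\tfrac{1+\beta}2,\beta-1\big)<\gamma<\min(\beta,d+1).$$
This interval is nonempty because $\beta<d+2$. Apply Proposition 8 in case (a).

If $\beta\le1$, let $\gamma_*\ge\beta$ be the supremum of the exponents $\gamma$ for which $D(r)\lesssim r^{-\gamma}$ holds uniformly over all minimizers. Suppose $\gamma_*\le1$. Apply case (b) and let $\gamma\uparrow\gamma_*$. We obtain
$$\gamma_*\ge\frac{\beta+(1+\beta)\gamma_*}2,\qquad\text{that is,}\qquad(1-\beta)\gamma_*\ge\beta.$$
So either $\gamma_*>1$ or this inequality holds, which proves the claim for $\beta\le\frac12$. For $\beta>\frac12$ the inequality contradicts $\gamma_*\le1$. Hence $\gamma_*>1$, and case (a) applies. ∎

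## 7. Proofs of Theorems A and C

**Theorem A.** Let $\beta>\frac12$ and let $B\subset M$ be a Borel set. Let $v_B$ be the volume of the $1$-neighbourhood of $\partial B$. This neighbourhood is covered by $O(v_B)$ unit balls. Mollify $1_B$ to $\chi$ as in Lemma 5. Then $|\int(1_B-\chi)\,d\nu|\lesssim v_B$. By (3) and Corollary 9,
$$\Big|\int\chi\,d\nu\Big|\le\sum_r\Big|\int\nabla\chi\cdot\nabla\Delta^{-1}\Lambda_r\nu\,dx\Big|\lesssim v_B\sum_r r\min(1,r^{-\beta-1/2})\lesssim v_B.$$
Divide by $N$ and rescale. Changing the radius of the neighbourhood by a constant factor changes its volume by at most a constant factor. For a cap, $v_B\lesssim L^{d-1}$, and hence $\operatorname{disc}(X)\lesssim L^{-1}\asymp N^{-1/d}$.

If $\beta\le\frac12$, take $\beta/(1+\beta)<\gamma<\beta/(1-\beta)$. Apply Lemma 5 in case (b) to a cap $B$, at scale $r_*$. This gives $|\nu(B)|\lesssim L^{d-\gamma}$. ∎

**Theorem C.** The hypothesis $d/2<t<\beta+\frac12$ forces $\beta>\frac12$. The worst-case error is the $H^{-t}(\mathbb S^d)$ norm of the rescaled measure $\nu/N$. Its square is at most a constant times
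$$\sum_r(r/L)^{2t}\,N^{-1}\|\Lambda_r\nu\|_{L^2(M)}^2.$$
For $r<1$, (1) gives $\|\Lambda_r\nu\|_\infty\lesssim r^{-d}$ and $\|\Lambda_r\nu\|_1\lesssim N$. For $r\ge1$, use Corollary 9. The sum is therefore at most a constant times
$$L^{-2t}\Big(\sum_{r<1}r^{2t-d}+\sum_{r\ge1}r^{2t-2\beta-1}\Big)\lesssim N^{-2t/d}.\qquad∎$$
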